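\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\QQ}{\overline{\mathbb{Q}}}
\newcommand{\Qtr}{\mathbb{Q}^{\mathrm{tr}}}
\newcommand{\Qcm}{\mathbb{Q}^{\mathrm{cm}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\br}{\mathbf{r}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\GL}{GL}
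\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\title[Zero-cycles on the Fermat quartic]{Twists of rank one and Beilinson's conjecture for zero-cycles on the Fermat quartic surface over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega$ be the field generated by the fourth roots of all totally real algebraic numbers. It contains every CM field. We show that, over any number field inside $\Omega$, the whole Albanese kernel is torsion for the Fermat quartic surface and for every power of the elliptic curve $y^2=x^3+x$, as Beilinson predicted. We deduce this from the Birch and Swinnerton-Dyer rank formula for quartic twists of rank at most one, a special case of a recently announced theorem. The proof moves an arbitrary zero-cycle, within its rational equivalence class, onto pairs of twists of rank one. There it becomes a special cycle on a Shimura surface.
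\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over $\QQ$. Inside the Chow group $\CH_0(X)$ lie the subgroup $F^1(X)$ of classes of degree zero and the kernel $F^2(X)$ of the Albanese map on $F^1(X)$. By Rojtman's theorem \cite{Roj}, $F^2(X)$ is a $\Q$-vector space. Mumford \cite{Mum} showed that over $\C$ one nonzero holomorphic $2$-form on a surface makes the analogous group infinite-dimensional. Algebraic points should behave in the opposite way.

\begin{conj}[Beilinson \cite{Bei}]\label{conj}
For every smooth projective $X$ over $\QQ$, we have $F^2(X)=0$.
\end{conj}

Suppose $X$ is defined over $L\subset\QQ$, and let $G_L$ be the absolute Galois group of $L$. We say that the conjecture \emph{holds for $X$ over $L$} if $F^2(X)^{G_L}=0$. Equivalently, the Albanese kernel of the $L$-variety $X$ is torsion. Conjecture \ref{conj} asks for this over every number field.

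For an abelian variety, $F^2$ is generated by the cycles $z_{a,b}=[a+b]-[a]-[b]+[0]$. Gazaki and Love \cite{GL} construct many hyperelliptic curves in a product of elliptic curves. With them they prove $z_{a,b}=0$ for all rational points $a,b$ on thousands of products over $\Q$. The conjecture over $\Q$ asks for much more, since it involves closed points of every degree. In this article we treat all closed points at once, on a classical family of varieties and over a large class of fields.

For $a\ne0$ let $E_a$ be the elliptic curve $y^2=x^3+ax$. Let $\Qtr$ be the field of totally real algebraic numbers, and let $\Omega$ be generated by all fourth roots of elements of $\Qtr$. Then $\Omega$ contains $\Qcm=\Qtr(\sqrt{-1})$, hence all CM fields and all abelian number fields. It also contains fields such as $\Q(\sqrt[4]{2})$. We need the following case of the Birch and Swinnerton-Dyer conjecture.

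\begin{quote}
\textbf{(R)} Let $F$ be a totally real number field and $a\in F^\times$. If $E_a(F)$ has rank $r\le1$ and the Tate--Shafarevich group of $E_a/F$ has no $2$-torsion, then $\ord_{s=1}L(E_a/F,s)=r$.
\end{quote}

Statement (R) is a special case of the rank formula over number fields announced by OpenAI \cite[Theorem 1.1]{OAI}. We know that theorem through the account in \cite[Section 1]{Geh} and have not examined its proof. We therefore display (R) as a hypothesis wherever it is used. Nothing else in the article is conditional.

\begin{theo}[cf.\ Theorem \ref{general}]\label{main}
Assume \textup{(R)}. Let $A/\Omega$ be an abelian variety isogenous over $\Omega$ to a power of $E_1$. Then Beilinson's conjecture holds for $A$ over $\Omega$. In particular $z_{a,b}=0$ for all $a,b\in A(\Omega)$.
\end{theo}

\begin{theo}[cf.\ Theorem \ref{general}]\label{fermat}
Assume \textup{(R)}. Let $X$ be the $K3$ surface
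\[a_0x_0^4+a_1x_1^4+a_2x_2^4+a_3x_3^4=0,\]
where the $a_j$ are nonzero and totally real. For every number field $L\subset\Omega$ containing the $a_j$, the group $\CH_0(X_L)$ has rank one. Any two points of $X(\Omega)$ are rationally equivalent over $\QQ$.
\end{theo}

The main step is Theorem \ref{generation}, which does not use (R). It says that the Galois-invariant part of $F^2(E_1\times E_c)$ is generated by pairs of points on quartic twists of rank exactly one. To prove it, we move a point along an elliptic fibration of the surface $(E_1\times E_c)/\mu_4$. Its class becomes a sum of two conjugate quadratic points depending on a parameter in $\mathbb P^1$. Both the quadratic field and the two twists vary with the parameter, and we choose it so that four Selmer groups are simultaneously as small as possible. By (R) and the Gross--Zagier formula, the new points are rational multiples of Heegner points. For those, a parity obstruction in the theta correspondence supplies the rational equivalence (Theorem \ref{heegner}).

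\subsection{Progress towards Beilinson's Conjecture}
Mildenhall \cite{Mil} and Otsubo \cite{Ots} studied the torsion subgroup of $\CH_0$ for self-products of elliptic curves and for the Fermat quartic. The papers \cite{Lov,GL24,GL} concern the finitely generated subgroup of the Albanese kernel that comes from rational points. Theorem \ref{main} makes that subgroup finite for every pair of quartic twists over $\Q$, whatever their ranks. This includes any two congruent number curves. A finite generation statement for abelian surfaces is claimed in the preprint \cite{Ban}; we do not use it. Our results stop short of Conjecture \ref{conj}, because the special cycles we use require a totally real base field.

Several ideas are borrowed. Prasanna and Srinivas used Heegner points to annihilate zero-cycles in examples (unpublished; see \cite{Lov}). The generating series in Section \ref{sec:heegner} is Kudla's \cite{Kud}. Its modularity over $\Q$ is due to W.~Zhang \cite{Zha} and Bruinier--Westerholt-Raum \cite{BWR}, and over totally real fields it was reduced to convergence in \cite{YZZ09}. Our proof of convergence follows the strategy of Pollack \cite{Pol}; see \cite{Rau} for the unitary analogue. Shrinking Selmer groups in a pencil by means of auxiliary primes goes back to Swinnerton-Dyer (see \cite{CSS}), and for twists to Mazur--Rubin \cite{MR}. Koymans--Pagano \cite{KP} and Zywina \cite{Zyw} combined such descents with Kai's theorem on prime values of linear forms.

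\subsection*{Results in higher dimensions}
Section \ref{sec:higher} passes from surfaces over $\Qtr$ to varieties of any dimension over $\Omega$. It covers every variety dominated by a product of curves whose Jacobians are isogenous to powers of $E_1$.

\section{Rational Equivalences from Heegner Points}\label{sec:heegner}

For points $P,Q$ on elliptic curves $E,E'$ over $\QQ$, put
\[\{P,Q\}=[(P,Q)]-[(P,0)]-[(0,Q)]+[(0,0)]\in F^2(E\times E').\]
This symbol is bilinear, and $[(P,Q)]\mapsto\{P,Q\}$ is a projection of $\CH_0(E\times E')$ onto $F^2(E\times E')$. In this section $F\subset\R$ is a totally real number field other than $\Q$, with ad\`ele ring $\A$.

\begin{theo}\label{heegner}
Let $E,E'$ be modular elliptic curves over $F$ that are not isogenous over $F$. Let $K/F$ be a CM extension. Suppose that
\begin{itemize}
\item among the places where $E$ or $E'$ has bad reduction, at most one is not split in $K$;
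\item $E(K)$ and $E'(K)$ have rank one, and $L(E/K,s)$ and $L(E'/K,s)$ have simple zeros at $s=1$.
\end{itemize}
Then $\{P,Q\}=0$ for all $P\in E(F)$ and $Q\in E'(F)$.
\end{theo}

Averaging projects $F^2(E\times E')$ onto its $G_F$-invariants, which contain $\{P,Q\}$. So we fix a $G_F$-invariant linear form $\lambda\colon F^2(E\times E')\to\Q$, and it suffices to prove $\lambda\{P,Q\}=0$.

\subsection{Shimura curves}
We recall what we need from \cite[Chapters 1 and 3]{YZZ13}. Let $\pi\not\cong\pi'$ be the cuspidal representations attached to $E,E'$, and let $\chi_K$ be the character of $K/F$. Let $\Sigma$ be the set of places $v$ where the local root number of $\pi_K$ differs from $\chi_{K,v}(-1)$. It contains the real places, and its finite members are bad for $E$ and not split in $K$. Its cardinality is odd, because the global sign is $-1$. There is at most one candidate for a finite member, so $\pi'$ gives the same set.

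Let $B/F$ be the quaternion algebra ramified at the places of $\Sigma$ other than $F\subset\R$. The associated Shimura curves $X_U$ are projective and connected over $F$, with
\[X_U(\C)=B^\times\backslash\mathfrak H^\pm\times B^\times(\A_f)/U.\]
Each geometric component $\alpha$ carries a normalized Hodge class $\xi_\alpha$ of degree one. These classes are compatible with pushforward in the tower. Let $\Pi$ be the space of rational multiples of $F$-morphisms $X_U\to E$, for all $U$, that kill every $\xi_\alpha$. Define $\Pi'$ likewise. These are the representations of $B^\times(\A_f)$ corresponding to $\pi,\pi'$. They are irreducible, self-dual and non-isomorphic, and the centre acts trivially.

Embed $K$ in $B$, let $z_0\in\mathfrak H$ be its fixed point, and put $C_K=K^\times\A_f^\times\backslash\A_{K,f}^\times$. For $f$ in $\Pi$ or $\Pi'$ let
\[P(f)=\int_{C_K}f([z_0,t])\,dt,\]
an element of $E(K)_\Q$ or $E'(K)_\Q$. Since the zeros are simple, the Gross--Zagier formula \cite[Theorem 1.3]{YZZ13} gives $f\in\Pi$ and $f'\in\Pi'$ with $P(f)\neq0$ and $P(f')\ne0$.

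\subsection{Special zero-cycles}
Let $V$ be $B$ with its reduced norm. The group $H=\mathrm{GSpin}(V)$ consists of the pairs in $B^\times\times B^\times$ with equal norms, acting by $x\mapsto g_2xg_1^{-1}$. Its tower of Shimura surfaces $M$ maps to $X\times X$. Given $f\in\Pi$ and $f'\in\Pi'$, push a zero-cycle on $M$ forward by $f\times f'$, project to $F^2(E\times E')$ and apply $\lambda$. After dividing by the degree over a fixed level, this defines a linear form $\lambda_{f,f'}$ on the direct limit of the groups $\CH_0(M)_\Q$.

For a Schwartz function $\phi$ on $V(\A_f)^2$ and a totally positive semidefinite symmetric $2\times2$ matrix $T$ over $F$, let $Z(T,\phi)$ be Kudla's weighted zero-cycle \cite{Kud,YZZ09}. It is a weighted sum over pairs of vectors with moment matrix $T$. Put
\[a(T,\phi)=\lambda_{f,f'}(Z(T,\phi)),\qquad
\theta(g;\phi,f,f')=\sum_Ta(T,\omega(g_f)\phi)\,W_T(g_\infty).\]
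Here $g\in\Sp_4(\A)$, $\omega$ is the Weil representation, and $W_T$ is the holomorphic Whittaker function of parallel weight $2$. The construction is invariant under the diagonal action of $H(\A_f)$ on $(\phi,f\otimes f')$.

\begin{lem}\label{singular}
If $\det T=0$, then $a(T,\phi)=0$.
\end{lem}

\begin{proof}
The cycle $Z(0,\phi)$ is a multiple of the square of the Hodge class of $M$. Its image in $X\times X$ is a combination of the $\xi_\alpha\times\xi_\beta$, which contribute nothing.

If $T$ has rank one, the image of $Z(T,\phi)$ is a combination of images of the $\xi_\alpha$ under pairs of Hecke translations. Write $\xi_\alpha=\sum n_x[x]$ and $b_\alpha(f,f')=\sum n_x\lambda\{f(x),f'(x)\}$. It suffices to show that the bilinear form $b_\alpha$ vanishes. The group $G_F$ permutes the components transitively and fixes $\lambda,f,f'$, so $b_\alpha$ does not depend on $\alpha$. Hence it is a $B^\times(\A_f)$-invariant pairing of $\Pi$ with $\Pi'$, and so it is zero.
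\end{proof}

\begin{lem}\label{cusp}
The series $\theta(g;\phi,f,f')$ is a holomorphic cusp form on $\Sp_4(\A)$.
\end{lem}

\begin{proof}
By \cite[Theorem 1.2]{YZZ09}, the series obtained from a linear form on the Chow group is automorphic provided that it converges absolutely. Convergence is Proposition \ref{convergence}. Cuspidality follows from Lemma \ref{singular}.
\end{proof}

\begin{lem}\label{vanish}
We have $a(T,\phi)=0$ for all $T,\phi,f,f'$.
\end{lem}

\begin{proof}
Otherwise the forms $\theta$ have a nonzero projection to an irreducible cuspidal representation $\sigma$ of $\Sp_4(\A)$. Let $\mathbb V_v=V_v$ for finite $v$, and let $\mathbb V_v$ be positive definite of dimension $4$ for real $v$. Then $\sigma_v$ is a quotient of the Weil representation for $\mathbb V_v$ at every place. At finite places this holds by construction. At real places $\sigma_v$ is the lowest weight module of scalar weight $2$, which is generated by the Gaussian.

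The $H(\A_f)$-invariance and the unramified theta correspondence \cite{Ral} give the partial standard $L$-function
\[L^S(s,\sigma)=\zeta_F^S(s)\,L^S(s,\pi\times\pi').\]
The last factor is finite and nonzero at $s=1$ \cite{Sha}, so $L^S(s,\sigma)$ has a pole there. By Kudla--Rallis \cite[Theorem 7.2.5]{KR}, such a pole implies that $\sigma$ has a nonzero global theta lift to $O(V')$, for a quadratic space $V'/F$ of dimension $4$ and square discriminant. Replacing $V'$ by $-V'$ if necessary, each $\sigma_v$ is a quotient of the Weil representation for $V'_v$.

By the conservation relation \cite{SZ}, if a representation of $\Sp_{2n}(F_v)$ occurs for two spaces with the same discriminant character in different Witt towers, then their dimensions add up to at least $4n+4$. As $4+4<12$, we get $V'_v\cong\mathbb V_v$ for all $v$. So $V'$ is anisotropic exactly at the places of $\Sigma$, an odd number. This is impossible, since $V'$ is a scalar multiple of the norm form of a quaternion algebra over $F$.
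\end{proof}

\begin{proof}[Proof of Theorem \ref{heegner}]
Take $\kappa\in K\setminus F$, and let $T$ be the moment matrix of $\mathbf x=(1,\kappa)\in V^2$. The stabilizer of $\mathbf x$ in $H$ is the diagonal $K^\times$. Its fixed points are $(z_0,z_0)$ and $(\bar z_0,\bar z_0)$. Choose $\phi$ whose restriction to $H(\A_f)\mathbf x$ is the characteristic function of the orbit of $\mathbf x$ under a small compact open subgroup. Then Lemma \ref{vanish} says that
\[\sum_{z\in\{z_0,\bar z_0\}}\int_{C_K}\lambda\{f([z,t]),f'([z,t])\}\,dt=0.\]
Complex conjugation sends $[z_0,t]$ to $[\bar z_0,t]$ \cite{MS}. Since $\lambda$ is Galois invariant, the two integrals are equal, and so each vanishes. Now replace $f'$ by its translate under $t'\in\A_{K,f}^\times$ and integrate over $t'\in C_K$. This gives $\lambda\{P(f),P(f')\}=0$. For suitable $f,f'$, these two points span $E(K)_\Q$ and $E'(K)_\Q$.
\end{proof}

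\section{Producing twists of rank one}

\begin{defn}\label{good}
Let $F\neq\Q$ be a totally real number field. A pair $D,D'\in F^\times$ is \emph{good} if there is a totally negative $\eta\in F$ such that
\begin{enumerate}
\item $E_D$ and $E_{D'}$ have rank one and are not isogenous over $F$;
\item $E_{D\eta^2}$ and $E_{D'\eta^2}$ have rank zero;
\item the Tate--Shafarevich groups of these four curves have no $2$-torsion;
\item at most one place that is bad for $E_D$ or $E_{D'}$ fails to split in $F(\sqrt\eta)$.
\end{enumerate}
A \emph{good symbol} is the image of some $\{P,Q\}$, with $P\in E_D(F)$ and $Q\in E_{D'}(F)$ for a good pair, under $\QQ$-isomorphisms of the two factors.
\end{defn}

The goal of this section is the following unconditional result.

\begin{theo}\label{generation}
Let $c\in\Qtr$ be positive under some real embedding. Every element of $F^2(E_1\times E_c)$ fixed by $G_{\Qtr}$ is a rational linear combination of good symbols.
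\end{theo}

The proof is given in Section \ref{sec:proof}. The most important step is Proposition \ref{descent}.

\subsection{A quotient surface as an elliptic fibration}\label{sec:surface}
Let $A=E_1\times E_c$, and let $\iota(x,y)=(-x,\sqrt{-1}\,y)$ on each $E_a$. For a homomorphism $\varphi\colon E_1\to E_c$, the point $b=(P,\varphi P)$ lies on an elliptic subgroup, so $0=z_{b,b}=2\{P,\varphi P\}$ (cf.\ \cite[Section 2]{GL}). Polarizing gives $\{P,\varphi P'\}=-\{P',\varphi P\}$. Applying this to an isomorphism $\varphi$ and to $\varphi\iota$, we find $\{\iota P,Q\}=\{P,\iota Q\}$.

Hence the symbol is invariant under the action of $\mu_4$ generated by $(\iota,\iota^{-1})$. Let $Y$ be a resolution of $A/\mu_4$. The symbol descends to a Galois-equivariant surjection
\[\zeta\colon\CH_0(Y)_\Q\longrightarrow F^2(A).\]

For $u\ne0,1$ put $D(u)=-u(1-u)^2$. The curve $E_{D(u)}$ contains the point
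\[P_u=\bigl(u(u-1),\,u(u-1)^2\bigr).\]
Write $D=D(u)$ and $D'=D(u')$. If $d^4=D$ and $cd'^4=D'$, then the scalings $(x,y)\mapsto(x/d^2,y/d^3)$ by $d$ and $d'$ carry $(P_u,P_{u'})$ to a point of $A$. Every point of $A$ with neither coordinate $2$-torsion arises from a unique quadruple $(u,u',d,d')$. The group $\mu_4$ multiplies $d$ and $d'$ by inverse roots of unity. With $z=dd'$, we obtain the open subset
\[Y^\circ=\{(u,u',z): DD'=cz^4\neq0\}\subset Y.\]
On it, $\zeta(u,u',z)$ is the image of $\{P_u,P_{u'}\}$.

Put $s=z^2/((1-u)(1-u'))$, so that $uu'=cs^2$. If $cs^2\ne1$, the fibre of $s$ is the complement of the $2$-torsion in the elliptic curve
\[\Gamma\colon\ (uz)^2=s\,u(1-u)(u-cs^2).\]
Its origin $O$ is at $u=\infty$, and all its $2$-torsion is rational. Let $R$ be the point with $u=0$. Translation by $R$ interchanges $u$ and $u'$. The point $O$ lies under $0\times E_c$, so $\zeta(O)=0$. Therefore
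\begin{equation}\label{hom}
\zeta\text{ restricts to a group homomorphism }\Gamma(\QQ)\to F^2(A).
\end{equation}

The next lemma lets us choose the points to which \eqref{hom} is applied.

\begin{lem}\label{moving}
Let $X$ be a smooth projective geometrically connected variety of positive dimension over a totally real number field $L_0$. Let $X^\circ\subset X$ be a dense open subset with points over every real completion. Let $v_1,\dots,v_m$ be distinct finite places, $k_j$ a finite extension of $(L_0)_{v_j}$, and $\mathcal U_j\subset X^\circ(k_j)$ a nonempty open set. Then $\CH_0(X)_\Q$ is spanned by closed points $p\in X^\circ$ whose residue field is totally real and has, for each $j$, a dense $L_0$-embedding in $k_j$ that takes $p$ into $\mathcal U_j$.
\end{lem}

\begin{proof}
Let $Z$ be a zero-cycle. Choose a real algebraic point of $X^\circ$ for each real place, and an algebraic point of each $\mathcal U_j$ that generates $k_j$. By Bertini's theorem there is a smooth geometrically connected curve $C\subset X$ over $L_0$ through these points and the support of $Z$.

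Let $v$ run over the real places and the $v_j$. Take a divisor $H$ on $C$ whose degree $n$ is large and sufficiently divisible. Over each completion, choose a reduced effective divisor $B_v$ of degree $n$ on $C\cap X^\circ$. We require its points to be real if $v$ is real, and to come from points of $\mathcal U_j$ generating $k_j$ if $v=v_j$. Put $Z'=nZ-\deg(Z)H$.

The local points of the Jacobian of $C$ form compact groups. So for suitable $N\geq1$, all the classes $N(H-B_v)$ and $NZ'$ are as close to zero as we wish. The map $\mathrm{Sym}^nC\to\mathrm{Pic}^nC$ is smooth. Hence, over each completion, both $NH$ and $NH+NZ'$ are linearly equivalent to sums of $N$ divisors close to $B_v$. We may take these disjoint, since they move in base point free systems. Hilbert's irreducibility theorem with weak approximation \cite{Eke} gives closed points in $|NH|$ and $|NH+NZ'|$ close to these local divisors. By Krasner's lemma they have the required properties, and $Z$ lies in their span.
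\end{proof}

\subsection{Descent by a $2$-isogeny}
For a field $k$ write $k^\times/2=k^\times/k^{\times2}$. There is a homomorphism $\delta\colon E_a(k)\to k^\times/2$ with $\delta(x,y)=x$ for $x\neq0$ and $\delta(0,0)=a$. For a local field $k$ let $W(a)$ be its image, which depends only on $a$ modulo fourth powers. Local duality says that $W(-4a)$ is the orthogonal complement of $W(a)$ for the Hilbert symbol. Over a number field $F$, let $\Sel(a)\subset F^\times/2$ be the group cut out by all the local groups $W_w(a)$. We use the standard formulas
\begin{equation}\label{formulas}
2^{\operatorname{rank}E_a(F)+2}=|\delta E_a(F)|\cdot|\delta E_{-4a}(F)|,\qquad
\frac{|\Sel(a)|}{|\Sel(-4a)|}=\prod_w\frac{|W_w(a)|}{2};
\end{equation}
see \cite[Section 2.1]{Zyw}. If both Selmer groups come from rational points, then the Tate--Shafarevich group of $E_a$ has no $2$-torsion.

\begin{lem}\label{local}
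Let $k$ be a local field of characteristic zero and $a\in k^\times$.
\begin{enumerate}
\item If $k=\R$, then $W(a)$ is trivial for $a>0$ and is everything for $a<0$.
\item Suppose the residue characteristic is odd. If $\ord a\equiv0\pmod4$, then $W(a)$ consists of the unit classes. If $\ord a$ is odd, or if $\ord a\equiv2\pmod4$ and $-a$ is not a square, then $W(a)=\langle a\rangle$.
\item Suppose the residue characteristic is $2$ and $\ord a=3$. Then $1-\varpi\notin W(a)$ for every uniformizer $\varpi$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is clear, and the first case of (2) is that of good reduction. If $\ord a$ is odd, the orthogonal groups $W(a)\ni a$ and $W(-4a)\ni-a$ are both nontrivial, so both have order $2$.

For the remaining cases, a point with $y\ne0$ satisfies
\[x\equiv1+a/x^2\equiv a(1+x^2/a)\quad\text{modulo squares.}\]
Let $\ord a=2$ in (2). If $\ord x\neq1$, this gives $x\in\langle a\rangle$. If $\ord x=1$ and $-a$ is not a square, then $\ord(y^2)=3$, which is absurd.

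In (3), if $\ord x\le1$, the first congruence shows that $\ord x$ is even. If $\ord x\geq2$, the second shows that it is odd. In both cases the unit that appears is $\equiv1\pmod{\varpi^3}$. A square that is $\equiv1\pmod\varpi$ is $\equiv1\pmod{\varpi^2}$. So $1-\varpi$ is not the class of a point.
\end{proof}

We will also use the following theorem of Kai \cite[Proposition 13.2]{Kai}, which extends \cite[Proposition 1.2]{HSW} to number fields. We state it in a form that is invariant under linear changes of variables.

\begin{theo}[Kai]\label{kai}
Let $L$ be a totally real number field, and let $S$ be a finite set of places containing those above $2,3,5,\infty$. Take six binary linear forms over $\OO_S$ whose pairwise resultants are units, and nonzero vectors $\bt_v\in L_v^2$ for $v\in S$. Then there is $\bt\in\OO_S^2$ at which the forms generate six distinct nonzero prime ideals of $\OO_S$. We can take $\bt$ arbitrarily close to $\bt_v$ at each finite $v\in S$, and a positive multiple of $\bt$ arbitrarily close to $\bt_v$ at each real $v$.
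\end{theo}

\subsection{Bounding the Selmer groups}

\begin{prop}\label{descent}
Let $L_1$ be a totally real number field, and let $c\in L_1^\times$ either be a square or take both signs. Let $p_0\in Y^\circ(L_1)$. Suppose that $\ord u(p_0)=3$ and $\ord u'(p_0)=1$ at two places of $L_1$:
\begin{itemize}
\item a place $v_2\mid2$ at which $-1$ and $c$ are squares;
\item a place $v_0\nmid2$ at which $c$ is a unit square and $-1$ is not a square.
\end{itemize}
Suppose also that $p_0$ has infinite order on its fibre $\Gamma$. Then there are a totally real field $F$ of degree $4$ over $L_1$ and points $p,p'\in\Gamma(F)\setminus\Gamma[2]$, conjugate over $L_1$, with $p+p'=2p_0$. The coordinates of $p$ have the following properties.
\begin{enumerate}
\item $\Sel(D)=\langle D,1-u\rangle$ and $\Sel(D')=\langle D',1-u'\rangle$ have order $4$. Neither contains $c$, unless $c$ is a square.
\item $\Sel(-4D)=\langle-D\rangle$ and $\Sel(-4D')=\langle-D'\rangle$ have order $2$.
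\item At some odd place $w_0$ of $F$, $\ord D$ is odd, $c$ is a unit square, and $-1$ is not a square.
\end{enumerate}
\end{prop}

\begin{proof}
Throughout, $G$ denotes one of the four functions $D,D',-4D,-4D'$ on $\Gamma$.

\medskip\noindent\textbf{Step 1: the pencil.}
Let $t\colon\Gamma\to\mathbb P^1$ be the double cover with fibres $\{p,2p_0-p\}$. It is ramified at the four rational points $p_0+\Gamma[2]$. Let $\ell_1,\dots,\ell_4$ be linear forms vanishing at the branch points. Scale them so that the cover is given by the square root of $\Delta=\ell_1\ell_2\ell_3\ell_4$. Let $\br_1,\br_2$ be vectors representing $t(O),t(R)$, and let $m_i$ be a linear form vanishing at $\br_i$. Since $p_0$ has infinite order, no two of these six forms are proportional.

The divisors of $u$ and $1-u$ are twice two distinct nonzero $2$-torsion classes. The functions $\ell_j/\ell_1$ give all such classes. So there are expressions $\nu,\mu$ of the form $\text{constant}\cdot\ell_1\ell_j$ that agree with $u,1-u$ modulo squares in $L_1(\Gamma)$. Modulo squares we have
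\[D\equiv-\nu,\qquad D'\equiv-c\nu,\qquad1-u\equiv\mu,\qquad1-u'\equiv s\mu.\]
The fibres of $t$ through $O$ and $R$ are split. Reading off leading coefficients from the equation of $\Gamma$ gives
\begin{equation}\label{values}
(\Delta,\nu,\mu)(\br_1)\equiv(1,-s,s),\qquad(\Delta,\nu,\mu)(\br_2)\equiv(1,-cs,1).
\end{equation}

Choose a finite set $S_1$ of places of $L_1$ containing $v_0$ and the places above $2,3,5,\infty$. Take it so large that, outside $S_1$, both $\Gamma$ and $t$ have good reduction and the six forms and the $\br_i$ are integral. We also require $c$, $s$, $cs^2-1$, the constants in $\nu$ and $\mu$, the $\ell_j(\br_i)$ and the pairwise resultants to be $S_1$-units. Let $L/L_1$ be a quadratic extension in which every place of $S_1$ splits. Let $S_0$ be the set of places of $L$ above $S_1$.

\medskip\noindent\textbf{Step 2: local conditions.}
Let $v$ be a place of $L$. We consider only vectors $\bt_v\in L_v^2$ whose fibre is unramified and avoids $\Gamma[2]$. That fibre is a point $p$ of $\Gamma$ over the quadratic algebra $L_v[\sqrt{\Delta(\bt_v)}]$. Let $V_v(G)\subset L_v^\times/2$ be the preimage of $W(G(p))$. If the fibre splits as $\{p,p'\}$, this means $V_v(G)=W(G(p))\cap W(G(p'))$. The group $V_v(G)$ is a locally constant function of the point $[\bt_v]\in\mathbb P^1(L_v)$.

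For $v\notin S_0$ and primitive $\bt_v\in\OO_v^2$, at most one of the six forms is not a unit. We use five types of pairs $(v,\bt_v)$.
\[
\begin{array}{l|l|c|c}
\text{type}&\text{condition}&G=D,D'&G=-4D,-4D'\\\hline
0&\text{all six forms are units}&\text{units}&\text{units}\\
\text{ramified}&\ord\ell_j=1&\text{all}&\text{all}\\
+&\ord m_i=1;\ c,s\text{ squares},\ -1\text{ not}&1&\text{units}\\
-&\ord m_i=1;\ c,-s\text{ squares},\ -1\text{ not}&\text{units}&1\\
\text{neutral}&\ord m_i=1;\ c,-1\text{ squares},\ s\text{ not}&\text{units}&\text{units}
\end{array}
\]
The last two columns give $V_v(G)$. To verify them, consider first a point that reduces to neither $O$ nor $R$. There $u,u'$ are units and $1-u,1-u'$ have even order, so $\ord G\equiv0\pmod4$. This gives the first two rows. If $\ord m_i(\bt_v)=1$, the fibre splits, and one of its points is of the kind just considered. At the other, $\ord G\equiv2\pmod4$, and $D\equiv D'\equiv s$ modulo squares by \eqref{values}. Lemma \ref{local}(2) and local duality give the last three rows.

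\medskip\noindent\textbf{Step 3: data and their Selmer groups.}
A \emph{datum} is a finite set $S\supset S_0$ with $\OO_S$ principal, together with vectors $\bt_v$ for $v\in S$. Let $\mathcal G_S=(\OO_S^\times/2)\times\langle\ell_1,\dots,\ell_4\rangle$, where the $\ell_j$ are formal symbols of order $2$. Let $U(G)$ be the kernel of the evaluation map
\[\mathcal G_S\longrightarrow\bigoplus_{v\in S}(L_v^\times/2)/V_v(G),\qquad\alpha\mapsto(\alpha(\bt_v))_v.\]
By class field theory, $\OO_S^\times/2$ has dimension $|S|$ and is its own orthogonal complement in $\bigoplus_{v\in S}L_v^\times/2$. So the cokernel of the evaluation map is dual to
\[U^*(G)=\Bigl\{\beta\in\OO_S^\times/2:\ \beta\perp V_v(G)\text{ for }v\in S,\ \prod_{v\in S}(\beta,\ell_j(\bt_v))_v=1\text{ for all }j\Bigr\},\]
and
\begin{equation}\label{dimension}
\dim U(G)-\dim U^*(G)=4+\sum_{v\in S}(\dim V_v(G)-1).
\end{equation}
The points $(0,0)$, $P_u$ and $P_{u'}$ show that $U(G)$ contains the group $\Lambda(G)$, where
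\begin{align*}
\Lambda(D)&=\langle\Delta,-\nu,\mu\rangle,&\Lambda(-4D)&=\langle\Delta,\nu\rangle,\\
\Lambda(D')&=\langle\Delta,-c\nu,s\mu\rangle,&\Lambda(-4D')&=\langle\Delta,c\nu\rangle.
\end{align*}
We will construct a datum with $U(G)=\Lambda(G)$ and $U^*(G)=1$ for all four $G$. Put
\[\Theta_+=\langle\Delta,-\nu,\mu,s,c\rangle,\qquad\Theta_-=\langle\Delta,\nu,-s,c\rangle.\]
Attach the sign $+$ to $D,D'$ and the sign $-$ to $-4D,-4D'$. If $G$ has sign $\pm$, then $\Theta_\pm=\Lambda(G)\times\langle\pm s,c\rangle$.

\medskip\noindent\textbf{Step 4: the initial datum.}
Each place of $S_1$ has two places $v',v''$ above it. Choose $\bt_{v'}$ as follows. Above $v_0$ and $v_2$, it represents $t(p)$ for a local point $p$ near $p_0$. Above a real place it is close to $\br_1$. Elsewhere it is arbitrary. Let $\bt_{v''}$ represent the translate of this fibre by $R$; at real places we can take it close to $\br_2$. Translation by $R$ interchanges $D$ and $D'$. Therefore:
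\begin{enumerate}
\item[(A)] the right side of \eqref{dimension} is the same for the two functions $G$ of each sign.
\end{enumerate}

At the place $v'$ above $v_2$, Lemma \ref{local}(3) gives $1-u'\notin W(D)$, while $1-u\in W(D)$. Hence $s\notin W(D)$. There $-1$ and $c$ are squares and $-4$ is a fourth power. So $V_{v'}(D)=V_{v'}(-4D)$ contains none of $\pm s,\pm cs$. The place $v''$ does the same for $D'$ and $-4D'$. In particular $s\notin\langle-1,c\rangle$ in $L^\times/2$. Also $-1\notin\langle c\rangle$, since $c$ is positive somewhere.

If $c$ is not a square, it is negative at some real place of $L_1$. There $D$ and $D'$ have opposite signs. So each $G$ is positive at a point of the fibre at $v'$ or at $v''$, and Lemma \ref{local}(1) gives $c\notin U(G)$. We have shown:
\begin{enumerate}
\item[(B)] $U(G)\cap\Theta_\pm=\Lambda(G)$ for $G$ of sign $\pm$.
\end{enumerate}

Now add one place $v_+$ of type $+$ and one place $v_-$ of type $-$. They exist by Chebotarev's theorem, since $-1\notin\langle\pm s,c\rangle$. Add places of type $0$ to make $\OO_S$ principal. Properties (A) and (B) persist whenever we add places of the five types.

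\medskip\noindent\textbf{Step 5: making $U^*(G)$ trivial.}
Adding a ramified place $v$ replaces each $U^*(G)$ by its subgroup of elements that are squares at $v$. Any nontrivial element is a nonsquare at infinitely many places. So after finitely many additions all four groups $U^*(G)$ are trivial. By (A), the two groups $U(G)$ of each sign then have the same dimension.

\medskip\noindent\textbf{Step 6: shrinking $U(G)$.}
Fix a sign $\pm$, with functions $G,G'$, and suppose $U(G)\ne\Lambda(G)$. Then $U(G')\ne\Lambda(G')$ too. By (B) we can pick $\alpha\in U(G)$ and $\alpha'\in U(G')$ outside $\Theta_\pm$.

Evaluation at $\bt_{v_\pm}$ sends $\alpha$, $\alpha'$ and all of $\Theta_\pm$ to squares, but not $-1$. So none of $-1,\alpha,\alpha',-\alpha\alpha'$ lies in $\Theta_\pm$. Hence there is a character $\chi$ of $\mathcal G_S/\Theta_\pm$ with
\[\chi(-1)=\chi(\alpha)=\chi(\alpha')=-1.\]

Choose $v\notin S$ whose quadratic residue symbol equals $\chi$ on $\OO_S^\times$. Choose $\bt_v\equiv\epsilon\br_i\pmod v$, with $\epsilon$ a unit and $\ord m_i(\bt_v)=1$. This pair has type $\pm$. We claim that, for suitable $i$ and $\epsilon$, the residue symbol of $\beta(\bt_v)$ equals $\chi(\beta)$ for all $\beta\in\mathcal G_S$. The group is generated by the constants and $\Delta,\nu,\mu,\ell_1$. By \eqref{values}, the claim holds for $\Delta$ and $\nu$ with either $i$. For the sign $+$ it also holds for $\mu$ with either $i$. For the sign $-$ we have $\chi(s)=-1$, so it holds for $\mu$ with exactly one $i$. Finally, the choice of $\epsilon$ takes care of $\ell_1$.

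Adding $(v,\bt_v)$ replaces $U(G)$ and $U(G')$ by the kernels of $\chi$, lowering both dimensions by one. It does not change the groups of the other sign. By \eqref{dimension}, all $U^*$ remain trivial. Repeating this, we reach $U(G)=\Lambda(G)$ and $U^*(G)=1$ for all $G$.

\medskip\noindent\textbf{Step 7: adjusting residue symbols.}
For $\theta\in\OO_S^\times$ put $e_i(\theta)=\prod_{v\in S}(\theta,m_i(\bt_v))_v$. We arrange that
\begin{equation}\label{neutral}
e_i(-1)=e_i(c)=1,\qquad e_i(s)=-1\qquad(i=1,2).
\end{equation}
Above each real place of $L_1$ there is a place $v$ with $\bt_v$ close to $\br_i$. Move $\bt_v$ slightly, to the other side of the line $m_i=0$. This changes neither the groups $V_v(G)$ nor the signs of the other five forms, and it multiplies $e_i(\theta)$ by the sign of $\theta$ at $v$. Since $c$ is a square or takes both signs, such moves achieve $e_i(-1)=e_i(c)=1$.

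If necessary, add a neutral place with $\ord m_i=1$; one exists because $s\notin\langle-1,c\rangle$. Among the six values in \eqref{neutral}, this changes only $e_i(s)$. It leaves each $U(G)$ unchanged, and hence each $U^*(G)$ trivial.

\medskip\noindent\textbf{Step 8: conclusion.}
Apply Theorem \ref{kai} to this datum. We obtain $\bt$, and primes $\mathfrak p_j=(\ell_j(\bt))$ and $\mathfrak q_i=(m_i(\bt))$. The $\mathfrak p_j$ have ramified type. The $\mathfrak q_i$ are neutral, by \eqref{neutral} and Hilbert reciprocity. All other places outside $S$ have type $0$. Put $F=L(\sqrt{\Delta(\bt)})$, and let $\{p,p'\}$ be the fibre over $\bt$. The field $F$ is totally real, and (3) holds at a place above $v_0$.

Let $\alpha\in\Sel(G(p))\subset F^\times/2$, and let $\beta$ be its norm to $L$. By local duality and the projection formula for Hilbert symbols, $\beta$ is orthogonal to $V_v(-4G)$ for every $v$. (Here we identify $16G$ with $G$.) So $\beta$ has even order outside $S$ and is a square at each $\mathfrak p_j$. By reciprocity, $\beta\in U^*(-4G)=1$.

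Hilbert's Theorem 90 now shows that $\alpha$ comes from $L^\times/2$. Any preimage lies in every $V_v(G)$, so it has even order outside $S$ and the $\mathfrak p_j$. It is therefore the value at $\bt$ of an element of $U(G)=\Lambda(G)$. Evaluation $\mathcal G_S\to F^\times/2$ has kernel $\langle\Delta\rangle$. So $\Sel(G(p))\cong\Lambda(G)/\langle\Delta\rangle$, which proves (1) and (2).
\end{proof}

\subsection{An auxiliary quadratic twist}

\begin{lem}\label{twist}
The pair $D,D'\in F^\times$ of Proposition \ref{descent} is good.
\end{lem}

\begin{proof}
All four Selmer groups come from rational points. So $E_D$ and $E_{D'}$ have rank one by \eqref{formulas}, and their Tate--Shafarevich groups have no $2$-torsion. The Galois group of $F(\sqrt{-1})$ acts on $\mathrm{Hom}(E_D,E_{D'})\cong\Z[\sqrt{-1}]$ through a quartic character attached to $D'/D$. This character is nontrivial, since $\ord_{w_0}(D'/D)\equiv2\pmod4$. So the curves are not isogenous over $F$.

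We claim that none of $-1$, $1-u$, $1-u'$, $-(1-u)(1-u')$ lies in $\langle D,D'\rangle=\langle D,c\rangle$. For the middle two this follows from Proposition \ref{descent}(1). For the other two we work at $w_0$. There $D,c,1-u,1-u'$ all lie in $\langle D\rangle$, by Lemma \ref{local}(2), while $-1$ does not.

Let $S$ be a finite set of places of $F$, containing those above $2$ and $\infty$, outside which $c,u,u',1-u,1-u'$ are units. By the claim there is a place $w_1\notin S$ at which $D,D'$ are squares and $-1,1-u,1-u'$ are not.

By Dirichlet's theorem for ray classes, there is a totally negative $\eta$ with the following properties. It is a square at the finite places of $S\setminus\{w_0\}$ and has any prescribed square class at $w_0$. It has order $1$ at $w_1$ and at one further place $w_2\notin S$, and it is a unit elsewhere outside $S$. Hilbert reciprocity computes the residue symbols of $S$-units at $w_2$. The symbol of $c$ is the sign of $\Nm_{F/\Q}(c)$, which is $1$. The classes of $-1$ and $D$ are independent at $w_0$. So we can choose the class of $\eta$ there to make $-1$ a square and $D$ a nonsquare at $w_2$.

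By Lemma \ref{local}, $W_w(D\eta^2)=W_w(D)$ for every $w\ne w_1$, while $W_{w_1}(D\eta^2)=1$. Hence $\Sel(D\eta^2)=\langle D\rangle$. The ratio in \eqref{formulas} drops from $2$ to $1$, so $\Sel(-4D\eta^2)=\langle-D\rangle$. Thus $E_{D\eta^2}$ has rank zero and no $2$-torsion in its Tate--Shafarevich group. The same argument applies to $D'$. Finally, every bad place other than $w_0$ splits in $F(\sqrt\eta)$.
\end{proof}

\subsection{Proof of Theorem \ref{generation}}\label{sec:proof}
The given class is fixed by $G_{L_0}$ for some totally real number field $L_0\ni c$. If $c$ is totally positive, enlarge $L_0$ so that $c$ is a square. Then $c$ is a square or takes both signs. The class lies in the image under $\zeta$ of the rational Chow group of $Y$ over $L_0$.

Let $k_0$ be the completion of $L_0$ at an odd place where $c$ is a unit square and $-1$ is not a square. Let $k_2$ be a finite extension of a $2$-adic completion that contains $\sqrt{-1}$ and $\sqrt[4]{c}$. Over both fields, the open subset of $Y^\circ$ given by $\ord u=3$ and $\ord u'=1$ is nonempty. Indeed, take $u'$ to be a uniformizer, choose $z$ with $\ord(cz^4)=4$, and solve for $u$ by Hensel's lemma. Also $Y^\circ$ has real points at every real place.

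By Lemma \ref{moving}, it suffices to treat $\zeta(p_0)$ for a totally real point $p_0$ that satisfies the two local hypotheses of Proposition \ref{descent}. Its fibre $\Gamma$ is smooth, since $cs^2=uu'\neq1$. If $p_0$ is torsion on $\Gamma$, then $\zeta(p_0)=0$ by \eqref{hom}. Otherwise Proposition \ref{descent} and \eqref{hom} give
\[2\zeta(p_0)=\zeta(p)+\zeta(p').\]
By Lemma \ref{twist}, applied to $p$ and to its conjugate $p'$, both terms are good symbols.\qed

\section{Higher dimensions}\label{sec:higher}

\begin{prop}\label{totallyreal}
Assume \textup{(R)}. For every nonzero $c\in\Qtr$, Beilinson's conjecture holds for $E_1\times E_c$ over $\Qtr$.
\end{prop}

\begin{proof}
The curves $E_c$ and $E_{-4c}$ are isogenous, so we may assume that $c$ is positive under some embedding. By Theorem \ref{generation}, it suffices to show that good symbols vanish. For a good pair, put $K=F(\sqrt\eta)$. Then $E_D(K)$ has rank one. By (R), the function $L(E_D/K,s)=L(E_D/F,s)L(E_{D\eta^2}/F,s)$ has a simple zero at $s=1$. The same holds for $D'$. Both curves are modular, as they have complex multiplication. So Theorem \ref{heegner} applies.
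\end{proof}

\begin{theo}\label{general}
Assume \textup{(R)}. Let $C_1,\dots,C_n$ be smooth projective curves over $\Omega$ whose Jacobians are isogenous over $\Omega$ to powers of $E_1$. Let $X/\Omega$ be smooth and projective, with a dominant rational map $C_1\times\dots\times C_n\dashrightarrow X$. Then Beilinson's conjecture holds for $X$ over $\Omega$.
\end{theo}

\begin{proof}
A multisection of the rational map makes $F^2(X)$ a Galois-equivariant direct summand of $F^2(\prod C_j)$. Over $\Omega$, each Chow motive $h^1(C_j)$ is a sum of copies of $h^1(E_1)$. So $F^2(\prod C_j)$ is a sum of copies of the groups $T_r$ with $r\geq2$. Here $T_r\subset\CH_0(E_1^r)$ is the summand spanned by the symbols
\[\{P_1,\dots,P_r\}=([P_1]-[0])\times\dots\times([P_r]-[0]).\]
We must show that $T_r^{G_\Omega}=0$.

Let $\iota$ act on the second factor. This makes $T_r$ a $\Q(\sqrt{-1})$-vector space on which $G_{\Qcm}$ acts linearly. By Kummer theory, $T_r^{G_\Omega}$ is a sum of eigenspaces for the quartic characters attached to elements of $\Qtr$. Replacing the second factor by $E_c$ twists the Galois action by such a character, and every such character occurs. So it suffices to show that the corresponding summand $T_r(c)$ for $E_1\times E_c\times E_1^{r-2}$ has no nonzero $G_{\Qcm}$-invariants.

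Complex conjugation anticommutes with $\iota$. Hence these invariants are spanned over $\Q(\sqrt{-1})$ by the $G_{\Qtr}$-invariants. By Lemma \ref{moving}, the latter are spanned by symbols $\{P_1,\dots,P_r\}$ of totally real points. Each of these vanishes, because $\{P_1,P_2\}=0$ by Proposition \ref{totallyreal}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{fermat}]
For Theorem \ref{main}, take every $C_j=E_1$. The surface in Theorem \ref{fermat} is isomorphic over $\Omega$ to the Fermat quartic. Let $C$ be the curve $x_0^4+x_1^4=x_2^4$, and let $\epsilon^4=-1$. As in \cite{SK}, the map
\[(x,y)\mapsto(x_0y_2:x_1y_2:\epsilon y_0x_2:\epsilon y_1x_2)\]
from $C\times C$ to the Fermat quartic is dominant. The three quotients of $C$ by a sign change show that its Jacobian is isogenous to $E_4\times E_4\times E_{-4}$. Over $\Omega$ this is $E_1^3$. So Theorem \ref{general} applies. The Albanese variety of a $K3$ surface is trivial, so $F^1(X)=F^2(X)$, and both assertions follow.
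\end{proof}

\appendix

\section{Convergence of the generating series}

We keep the notation of Section \ref{sec:heegner}. Let $d=[F:\Q]$, and write $\Nm$ and $\Tr$ for the product and the sum over the real embeddings.

\begin{prop}\label{convergence}
For fixed $\phi,f,f'$, the numbers $a(T,\phi)$ are bounded by a polynomial in $\Nm\det T$. In particular the series $\theta$ converges absolutely.
\end{prop}

\begin{proof}
By Lemma \ref{singular}, only totally positive definite $T$ occur, and they lie in a fixed lattice. We use two properties of the coefficients.

First, the definition of the cycles gives $a(T,\phi)=a({}^t\gamma T\gamma,\phi(\,\cdot\,\gamma^{-1}))$ for $\gamma\in\GL_2(F)$. In particular $a(T,\phi)$ is invariant under a congruence subgroup of $\GL_2(\OO_F)$.

Second, fix a totally positive $m$ and write $a(n,r)=a(T,\phi)$ for $T=\left(\begin{smallmatrix}m&r/2\\r/2&n\end{smallmatrix}\right)$. Then
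\[\Phi(\tau,z)=\sum_{n,r}a(n,r)\,e^{2\pi i\Tr(n\tau+rz)}\]
is a Jacobi form of parallel weight $2$ and index $m$, for a congruence subgroup of $\SL_2(\OO_F)$ that depends on $\phi$ but not on $m$. This is the inductive step of \cite{Zha,YZZ09}, which we recall. Group the terms by their first vector $x_1$, and decompose the second along $Fx_1\oplus x_1^\perp$. Then $\Phi$ becomes a finite sum of products of a unary Jacobi theta series with the series of special divisors on the Shimura curve of $x_1^\perp$. The latter is automorphic unconditionally \cite[Theorem 1.3]{YZZ09}. So $\SL_2(F)$ transforms $\Phi$ into the series attached to the Weil translates of $\phi$, and the stabilizer of $\phi$ fixes $\Phi$.

Below, constants $C$ do not depend on $m$. Put $\delta=n-r^2/4m$, which is totally positive. For $\alpha,\beta\in F\otimes\R$ let
\[h_{\alpha,\beta}(\tau)=e^{2\pi i\Tr(m\alpha^2\tau)}\Phi(\tau,\alpha\tau+\beta)
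=\sum_{n,r}a(n,r)\,e^{2\pi i\Tr\left((\delta+m(\alpha+r/2m)^2)\tau+r\beta\right)}.\]
Write $\tau=x+iy$. The function $h(\tau)=\Nm(y)\sup_{\alpha,\beta}|h_{\alpha,\beta}(\tau)|$ is locally bounded and invariant under the congruence subgroup.

A fundamental domain is covered by finitely many $\SL_2(F)$-translates of a Siegel set. That set consists of the points $x+i\rho y_0$ with $\rho\ge1$ and with $x,y_0$ in large compact sets. Let $\mathcal C$ be the union of the compact parts where $\rho=1$, and let $M=\sup_{\mathcal C}h$. At each cusp the exponents in the series above are totally positive. So by the maximum principle, $\sup_x|h_{\alpha,\beta}(x+i\rho y_0)|$ does not increase with $\rho$, for $\Phi$ and for each of its transforms. Also, a matrix of $\SL_2(F)$ with entries in a fixed fractional ideal sends $\tau$ to a point with $\Nm(\mathrm{Im})\le C\max(\Nm y,1/\Nm y)$. Together these facts give, for all $\tau$,
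\begin{equation}\label{growth}
|h_{\alpha,\beta}(\tau)|\le CM\max(1,\Nm(y)^{-2}).
\end{equation}
Take $\alpha=-r/2m$ and $y=1/\delta$, and extract a Fourier coefficient. We get
\begin{equation}\label{coefficient}
|a(n,r)|\le CM\max(1,\Nm(\delta)^2).
\end{equation}

Consider the holomorphic functions $\psi$ with $|\psi|\le C\max(1,\Nm(y)^{-2})$ and $\sup_{\mathcal C}\Nm(y)|\psi|\ge\frac12$. They form a compact family by Montel's theorem, and none of them vanishes identically on the slice $y=(1,\dots,1)$. So their suprema on this slice have a positive lower bound. By \eqref{growth}, it follows that
\[M\le C\sup_\alpha\sum_{n,r}|a(n,r)|\,e^{-2\pi\Tr\delta}\,e^{-2\pi\Tr(m(\alpha+r/2m)^2)}.\]
For fixed $r$, the sum of $\max(1,\Nm(\delta)^2)e^{-\pi\Tr\delta}$ over $n$ is at most $C$. The sum of the Gaussian over $r$ is at most $C(1+\Tr m)^{d/2}$. Use \eqref{coefficient} for the terms with $\Tr\delta>J$, where $J$ is a cutoff. This gives
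\[M\le C(1+\Tr m)^{d/2}\Bigl(\sup_{\Tr\delta\le J}|a(n,r)|+Me^{-\pi J}\Bigr).\]
Take $J=C'\log(2+\Tr m)$ with $C'$ large, and absorb the last term. Then \eqref{coefficient} becomes
\begin{equation}\label{sturm}
|a(n,r)|\le C(1+\Tr m)^{d/2}\max(1,\Nm(\delta)^2)\sup_{\Tr\delta'\le J}|a(n',r')|.
\end{equation}

Let $b(Y)$ be the supremum of $|a(T,\phi)|$ over $\Nm\det T\le Y$. By reduction theory only finitely many classes of $T$ occur, so $b(Y)$ is finite. Reduction theory also gives a finite subset of $\GL_2(F)$ with the following property. Every class contains a $T$ such that, for some $\gamma$ in this subset, the first entry $m$ of ${}^t\gamma T\gamma$ satisfies $\Tr m\le C(\Nm\det T)^{1/2d}$.

Apply \eqref{sturm} to the finitely many functions $\phi(\,\cdot\,\gamma^{-1})$. The determinant equals $m\delta$, and $\Nm m$ is bounded below. So for large $Y$,
\[b(Y)\le Y^C\,b\bigl(CY^{1/2}(\log Y)^d\bigr)\le Y^C\,b(Y^{2/3}).\]
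Iterating gives $b(Y)=O(Y^{3C})$.
\end{proof}

\end{document}
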